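\documentclass[12pt,reqno]{amsart}
\usepackage[margin=1.2in]{geometry}
\usepackage{amsmath,amssymb}
\usepackage[colorlinks]{hyperref}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newcommand{\eps}{\varepsilon}
\newcommand{\K}{\mathcal K}
\newcommand{\B}{\mathcal B}
\newcommand{\D}{\mathcal D}
\newcommand{\A}{\mathcal A}
\newcommand{\T}{\mathcal T}
\newcommand{\U}{\mathcal U}
\newcommand{\Lang}{\mathcal L}
\newcommand{\F}{\mathbb F}
\newcommand{\Ex}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\FOP}{\mathrm{FOP}}
\newcommand{\NFOP}{\mathrm{NFOP}}
\newcommand{\defn}[1]{\textbf{#1}}

\begin{document}
\title[Higher-order stable regularity]{Higher-order stable regularity for relational structures}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
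We prove a stable regularity lemma at every level of the hypergraph regularity hierarchy. Finite relational structures without the functional order property $\FOP_k$ have quasirandom decompositions in which the $k$-tuples receive polynomially many colors and, outside a small union of cells of lower order, every cell has density close to $0$ or $1$. For hereditary classes of arity $k+1$, this confinement of the irregular cells is equivalent to the absence of $\FOP_k$. The equivalence was previously known for $k\le2$.
We also show that for $k\ge2$ the stronger confinement to a small set of faces is not characterized by any order property. For $k=2$ this is the ``binary error'' of Terry and Wolf. The related strong $k$-stability of Chernikov and Towsner is not even a Borel condition.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

Malliaris and Shelah \cite{MS} proved that a graph without large half-graphs has an equitable partition into polynomially many parts in which every pair of parts is nearly complete or nearly empty. Ackerman, Freer, and Patel \cite{AFP} extended this to relational structures. Their hypothesis is strong enough that a partition of the vertices suffices, so the higher levels of hypergraph regularity never appear. This paper is about stable regularity at those higher levels.

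The regularity lemma for $(k+1)$-uniform hypergraphs \cite{Go,NRS,RS} colors the $j$-tuples of vertices for every $j\le k$. These colorings divide the $(k+1)$-tuples into \emph{cells}, and the hypergraph is quasirandom on most of them. Forgetting the coloring of the $k$-tuples gives a coarser division into \emph{lower cells}. A stable regularity lemma should say where the irregular cells lie, and there are two natural requirements. We speak of \emph{lower-order error} if they lie inside a small union of lower cells. We speak of \emph{face error} if, more restrictively, each of them has a face in a small union of lower cells of $k$-tuples. For graphs there is only one lower cell, so both requirements say that there are no irregular pairs.

Terry and Wolf \cite{TW} introduced these notions for $k=2$, under the names \emph{linear} and \emph{binary} error, and posed the problem of characterizing the hereditary classes that admit them. They proved that linear error is equivalent to the absence of the functional order property $\FOP_2$. This left open the case of higher arity, and the question of which order property corresponds to binary error. We settle both.

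Our main result, Theorem~\ref{main}, is a stable regularity lemma of every order $k$, for relations of any arity at least $k$. In the absence of $\FOP_k$, the $k$-tuples need only $O(\eps^{-d})$ colors, where $d$ is the height of a forbidden tree, and every cell outside a union of lower cells of measure at most $\eps$ has density within $\eps$ of $0$ or $1$. Theorem~\ref{char} gives the converse: a hereditary class of arity $k+1$ admits lower-order error exactly when it does not have $\FOP_k$. The bound on the top coloring is explicit. The bound on the lower colorings comes from compactness and is not.

Face error behaves differently. Theorem~\ref{noop} shows that for $k\ge2$ there is no notion of an ``order configuration of size $m$'' such that a hereditary class admits face error exactly when it omits these configurations for some $m$. This holds even if each size may comprise infinitely many configurations. Theorem~\ref{nonborel} shows that the strongly $k$-stable classes of Chernikov and Towsner \cite{CT3} do not form a Borel set. So no countable Boolean combination of conditions on finite substructures describes them.

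\subsection{Related work}
The case $k=1$ of Theorem~\ref{main} is, apart from the value of the exponent, the theorem of \cite{AFP}. See also Chernikov and Starchenko \cite{CS}, Chernikov and Towsner \cite{CT2}, and the sharp bounds for graphs of Coregliano and Jeronimo \cite{CJ}. For $3$-uniform hypergraphs, Theorem~\ref{char} is the main theorem of \cite{TW}. We take from there the idea that $\FOP_2$ detects half-graphs among the top-level classes of a decomposition. Abd Aldaim, Conant, and Terry \cite{ACT} developed the model theory of $\FOP_k$ for all $k$.

Under the weaker hypothesis of bounded $\mathrm{VC}_k$-dimension, most cells can be made homogeneous \cite{CT1}, and for $k=2$ polynomially many colors of pairs suffice \cite{Te}. Those results do not locate the exceptional cells.

Terry and Wolf \cite{TW} found two kinds of classes without binary error, one from hyperplanes and one from a construction of Green and Sanders \cite{GS}. Chernikov and Towsner \cite{CT3} showed that the hypergraphs embedding in both the half-simplex and the Green--Sanders example over $\F_3$ are strongly $2$-stable. Thus no single sequence of hypergraphs plays the role of the half-graphs. That result leaves room for a characterization by several kinds of configurations, which Theorem~\ref{noop} excludes. Our examples are variants of those of Green and Sanders.

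\subsection{Road map of the proofs}
We work in an ultraproduct, following Elek and Szegedy \cite{ES}. We run the splitting argument of \cite{MS} on sets of $k$-tuples, with the size of a set replaced by its conditional probability given all relations of arity less than $k$. If the splitting goes on too long, we obtain a tree whose leaves all have positive conditional probability on a common set. Such leaves can be arranged in any pattern on a $k$-dimensional grid, which produces $\FOP_k$. Hence there are large \emph{good} sets. As in \cite{MS,AFP}, random cutting gives an equitable partition into good sets. Averaging over one $k$-tuple of coordinates at a time shows that the resulting cells are almost homogeneous, conditionally on the lower-order information. Only at the end is that information approximated by finitely many colors, and this is the sole source of exceptional cells.

For face error we use the relation ``the sum of the arguments has an even number of leading zeros'' on $\F_p^n$. For fixed $p$ and growing $n$, every decomposition has many irregular cells at its own scale. As $p\to\infty$, bounded subsets of $\F_p$ behave like sets of integers, where Young's convolution inequality is strict away from point masses. This bounds the number of scales at which irregularity can be substantial, for all measures on the vertices. Consequently, if we stop each prime at some finite $n$, the union of the resulting classes is tame. A diagonal argument finishes the proof.

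\subsection{Notation}
Fix $k\ge1$ and a finite relational language $\Lang$ whose arities lie between $k$ and $q$. Throughout, $\K$ is a class of finite $\Lang$-structures. It is \emph{hereditary} if it is closed under isomorphism and induced substructures. We use the same letter for a structure $M$ and its underlying set, and write $\mu$ for normalized counting measure on any power of $M$.

For $x\in M^r$ and $S\subseteq[r]=\{1,\dots,r\}$, let $x_S$ be the corresponding subtuple. The $i$th \emph{face} of $x$ omits $x_i$. A \emph{box} is a product of subsets of $M$. A \emph{cylinder intersection} in $M^j$ is a set $Q_1\cap\dots\cap Q_j$ in which $Q_i$ does not depend on the $i$th coordinate. A \emph{complex} is a nonempty family of sets closed under subsets.

\begin{definition}
A \defn{$k$-decomposition} of $M$ consists of symmetric maps $\chi_j\colon M^j\to[\ell_j]$ for $1\le j\le k$, where the fibers of $\chi_1$, called \defn{vertex parts}, differ in size by at most $1$. It is \defn{$\delta$-quasirandom} if
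\[
\bigl|\mu(Q\cap\chi_j^{-1}(c))-\mu(Q)/\ell_j\bigr|\le\delta
\]
for all $j$, all $c\in[\ell_j]$, and all cylinder intersections $Q\subseteq M^j$.

A \defn{cell} of $M^r$ is obtained by prescribing $\chi_{|S|}(x_S)$ for all $S\subseteq[r]$ with $1\le|S|\le k$. A \defn{lower cell} is obtained by prescribing these values for $1\le|S|<k$. A \defn{block} is a product of vertex parts.
\end{definition}

\begin{lemma}\label{count}
Fix a $\delta$-quasirandom $k$-decomposition and a complex $\Delta$ on $[r]$. Let $Q=\bigcap_{T\in\Delta}Q_T\subseteq M^r$, where $Q_T$ depends only on $x_T$. Prescribe a color for each $T\notin\Delta$ with $|T|\le k$. Then the set of points of $Q$ with these colors has measure within $2^r\delta$ of $\mu(Q)\prod_T\ell_{|T|}^{-1}$, the product being over those $T$.
\end{lemma}
\begin{proof}
Drop the color conditions one at a time, largest $T$ first. When $T$ is dropped, no other remaining condition involves all coordinates in $T$. So once the coordinates outside $T$ are fixed, the other conditions define a cylinder intersection in $M^T$.
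\end{proof}

\begin{definition}
Let $C,E\subseteq M^r$. We call $C$ \defn{$\eps$-homogeneous} for $E$ if $\min(\mu(C\cap E),\mu(C\setminus E))\le\eps\mu(C)$. When $r=k+1$, we call $C$ \defn{$\eps$-regular} for $E$ if
$|\mu(E\cap C\cap Q)-e\,\mu(C\cap Q)|\le\eps\mu(C)$
for all cylinder intersections $Q\subseteq M^r$, where $e$ is the density of $E$ in $C$.
\end{definition}

An $\eps$-homogeneous set is $\eps$-regular. On the other hand, suppose that two cylinder intersections each cover a proportion at least $c$ of $C\neq\emptyset$, that one lies inside $E$, and that the other misses $E$. Then $C$ is not $\eps$-regular for any $\eps<c/2$.

For $\eps>0$ and a function $\delta\colon\mathbb N\to(0,1]$, an \emph{$(\eps,\delta,L)$-decomposition} is a $\delta(\max_j\ell_j)$-quasirandom $k$-decomposition with $1/\eps\le\ell_j\le L$ for all $j$.

\begin{definition}\label{errors}
Suppose all relations have arity $k+1$. The class $\K$ \defn{admits lower-order error} if for all $\eps$ and $\delta$ there is $L$ such that every $M\in\K$ with $|M|\ge L$ has an $(\eps,\delta,L)$-decomposition satisfying \textup{(a)} for each relation. It \defn{admits face error} if the same holds with \textup{(b)}.
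\begin{itemize}
\item[(a)] The lower cells of $M^{k+1}$ that contain a cell which is not $\eps$-regular have total measure at most $\eps$.
\item[(b)] There is a union $\Sigma$ of lower cells of $M^k$ with $\mu(\Sigma)\le\eps$ such that every tuple whose cell is not $\eps$-regular has a face in $\Sigma$.
\end{itemize}
\end{definition}

For $k=2$ these are the linear and binary $\mathrm{disc}_{2,3}$-error of \cite{TW}, except that there the colors of pairs need only be quasirandom in most places, with accuracy depending on $\ell_2$. Our versions therefore imply theirs. We prove Theorem~\ref{noop} for both versions.

\subsection{Stability}
Let $\Phi$ be the finite set of formulas $\varphi(x_1,\dots,x_k;y)$ obtained by permuting the variables of a relation symbol, where $y$ is the tuple of remaining variables. Given elements $a^s_j$ for $s\in[k]$ and $j\in[n]$, and given $i\in[n]^k$, write $a_i=(a^1_{i_1},\dots,a^k_{i_k})$. The following is the finite form of \cite[Proposition on equivalent forms of $\FOP_k$, \S2.1]{ACT}.

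\begin{definition}
A formula $\varphi\in\Phi$ has the \defn{functional order property} $\FOP_k$ in $\K$ if for every $n$ and every $f\colon[n]^k\to[n]$ there are $M\in\K$, elements $a^s_j$, and tuples $b_1,\dots,b_n$ such that
\[
M\models\varphi(a_i;b_j)\iff j\le f(i).
\]
The class $\K$ is $\NFOP_k$ if no $\varphi\in\Phi$ has $\FOP_k$ in $\K$.
\end{definition}

For $k=1$ this is the stability hypothesis of \cite{AFP}. As there, a tree version is more convenient.

\begin{definition}
Let $(G_j)_{j\in J}$ be finitely many subsets of a finite set $I$. We say that $\K$ \defn{encodes} this system if there are $\varphi_j\in\Phi$ such that for every $n$ and every $f\colon[n]^k\to I$ there are $M\in\K$, elements $a^s_j$, and tuples $(b_j)_{j\in J}$ with
$M\models\varphi_j(a_i;b_j)\iff f(i)\in G_j$.

The class $\K$ has the \defn{$(k,d)$-branching property} if it encodes a system with $I=\{0,1\}^d$ and $J=\{0,1\}^{<d}$ such that, whenever $\sigma\in I$ extends $\tau h$ with $h\in\{0,1\}$, we have $\sigma\in G_\tau\iff h=1$.
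\end{definition}

\begin{lemma}\label{hodges}
If $\K$ is $\NFOP_k$, then for some $d\ge1$ it does not have the $(k,d)$-branching property.
\end{lemma}
\begin{proof}
A binary relation that contains the above tree pattern contains a half-graph whose size tends to infinity with $d$ \cite[Lemma 6.7.9]{Ho}. Subsystems of encoded systems are encoded. So if $\K$ has the branching property for all $d$, then by the pigeonhole principle a single $\varphi\in\Phi$ encodes arbitrarily large half-graphs. This $\varphi$ has $\FOP_k$.
\end{proof}

\section{Goodness}

Let $M_n\in\K$ with $|M_n|\to\infty$, and let $X$ be their ultraproduct along a nonprincipal ultrafilter $\U$. We call $X$ a \emph{limit} of $\K$. Each finite power $X^I$ carries its Loeb measure $\mu$. We use two standard facts, for which see \cite{ES}: every measurable set differs by a null set from an internal set (an ultraproduct of subsets), and Fubini's theorem holds for $X^I\times X^J$. Equalities and inequalities between functions are meant almost everywhere.

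For a family $\Delta$ of subsets of $I$, let $\B_\Delta$ be the $\sigma$-algebra generated by the null sets and the measurable sets depending only on $x_T$ for some $T\in\Delta$. On $X^T$, let $\B$ be the $\sigma$-algebra corresponding to the proper subsets of $T$, and put
\[
Pg=\Ex(g\mid\B),\qquad P(A)=P\one_A .
\]
For $S\subseteq I$, let $\Gamma_S$ consist of the subsets of $I$ that do not contain $S$. The next lemma is standard; we include a proof for completeness.

\begin{lemma}\label{cond}
The following hold for bounded measurable functions on $X^I$.
\begin{itemize}
\item[(a)] If $g$ is a function of $x_T$ and $h$ is $\B_{\Gamma_T}$-measurable, then $\int gh=\int(Pg)h$, where $P$ is taken in $X^T$.
\item[(b)] If $\Delta,\Gamma$ are complexes and $f$ is $\B_\Delta$-measurable, then $\Ex(f\mid\B_\Gamma)$ is $\B_{\Delta\cap\Gamma}$-measurable.
\item[(c)] For $S\ne\emptyset$ and almost every $y\in X^{I\setminus S}$, we have $\Ex(f\mid\B_{\Gamma_S})(\cdot,y)=P(f(\cdot,y))$.
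\end{itemize}
\end{lemma}
\begin{proof}
(a) Fix the coordinates outside $T$. Then $h$ becomes $\B$-measurable.

(b) We induct on $|\Delta\setminus\Gamma|$, the case $\Delta\subseteq\Gamma$ being trivial. Take a maximal $T\in\Delta\setminus\Gamma$. No other member of $\Delta\cup\Gamma$ contains $T$. By linearity and density we may assume $f=gh$, where $g$ is a function of $x_T$ and $h$ is $\B_{\Delta\setminus\{T\}}$-measurable. By (a), replacing $g$ with $Pg$ does not change $\Ex(f\mid\B_\Gamma)$, and $(Pg)h$ is $\B_{\Delta\setminus\{T\}}$-measurable.

(c) Let $g=f-\Ex(f\mid\B_{\Gamma_S})$. For $x^0,x^1\in X^S$ and $\omega\in\{0,1\}^S$, put $x^\omega=(x_s^{\omega_s})_{s\in S}$. Then
\[
\int\prod_\omega g(x^\omega,y)\,dx^0\,dx^1\,dy=0,
\]
because for fixed $x^1$ the factors with $\omega\ne0$ are $\B_{\Gamma_S}$-measurable in $(x^0,y)$. Thus the box norm of $g(\cdot,y)$ vanishes for almost every $y$. By the Gowers--Cauchy--Schwarz inequality, $g(\cdot,y)$ is then orthogonal to all cylinder intersections, so $P(g(\cdot,y))=0$. Finally, $(f-g)(\cdot,y)$ is $\B$-measurable.
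\end{proof}

Let $\D$ be the family of all sets $\varphi(X^k;b)$, where $\varphi\in\Phi$ and $b$ is a tuple from $X$. It is invariant under permutations of coordinates.

\begin{definition}
A measurable $A\subseteq X^k$ is \defn{$\eta$-good} if for every $D\in\D$,
\[
\min\bigl(P(A\cap D),\,P(A\setminus D)\bigr)\le\eta\,P(A).
\]
\end{definition}

For $k=1$ the operator $P$ is integration, and this is goodness in the sense of \cite{MS}. In general it is a pointwise inequality between $\B$-measurable functions, and the side of $D$ that holds the majority may vary from point to point. In particular goodness is \emph{local}: if countably many sets $A_i$ are $\eta$-good and the sets $W_i\in\B$ are disjoint, then $\bigcup_i(A_i\cap W_i)$ is $\eta$-good.

The next proposition does the work that excellence does in \cite{MS,AFP}. On $X^r$, write $\B_{<k}$ for the $\sigma$-algebra corresponding to the sets of fewer than $k$ coordinates.

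\begin{proposition}\label{excellent}
Let $E\in\Lang$ have arity $r$, and put $K=\binom rk$. For each $k$-element $S\subseteq[r]$, let $A_S\subseteq X^k$ be $\eta$-good with $P(A_S)=1/\ell$. Put
\[
C=\{x\in X^r: x_S\in A_S\text{ for all }S\},\qquad e=\ell^K\,\Ex(\one_{E\cap C}\mid\B_{<k}).
\]
Then $0\le e\le1$ and $e(1-e)\le K\eta$.
\end{proposition}
\begin{proof}
By Lemma~\ref{cond}(a) we have $\Ex(\one_C\mid\B_{<k})=\ell^{-K}$, so $0\le e\le1$. Fix $W\in\B_{<k}$ of positive measure, and let $\nu$ be $\mu$ conditioned on $C\cap W$. All the conditions defining $C\cap W$ other than $x_S\in A_S$ are $\B_{\Gamma_S}$-measurable. Hence conditional expectation onto $\B_{\Gamma_S}$ with respect to $\nu$ is given by
\[
Q_Sf=\ell\,\Ex\bigl(f\,\one_{A_S}(x_S)\mid\B_{\Gamma_S}\bigr).
\]
By Lemma~\ref{cond}(c) and goodness, $u=Q_S\one_E$ satisfies $\min(u,1-u)\le\eta$. Therefore
\[
\|\one_E-Q_S\one_E\|_{L^1(\nu)}=2\int u(1-u)\,d\nu\le2\eta .
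\]

List the sets $S$ as $S_1,\dots,S_K$, and put $g=Q_{S_K}\cdots Q_{S_1}\one_E$. Each $Q_S$ is a contraction of $L^1(\nu)$, so $\|\one_E-g\|_{L^1(\nu)}\le2K\eta$. Since $S_{i+1}\in\Gamma_{S_1}\cap\dots\cap\Gamma_{S_i}$, Lemma~\ref{cond}(b) shows inductively that the function obtained after $i$ steps is measurable for the complex $\Gamma_{S_1}\cap\dots\cap\Gamma_{S_i}$. So $g$ is $\B_{<k}$-measurable. Each $Q_S$ preserves $\nu$-conditional expectations onto $\B_{<k}$, and thus $g=e$ on $W$.

We conclude that $2\int e(1-e)\,d\nu\le2K\eta$. On $\B_{<k}$ the measure $\nu$ is just $\mu$ conditioned on $W$, and $W$ was arbitrary.
\end{proof}

\section{Obtaining good sets}

We first show that sets whose conditional probabilities are simultaneously positive can be arranged on a grid in any pattern.

\begin{lemma}\label{grid}
Let $(Y_\sigma)_{\sigma\in I}$ be finitely many measurable subsets of $X^k$. Suppose that all $P(Y_\sigma)$ are positive on some $W\in\B$ with $\mu(W)>0$. Then for every $f\colon[n]^k\to I$ there are elements $a^s_j\in X$ with $a_i\in Y_{f(i)}$ for all $i\in[n]^k$.
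\end{lemma}
\begin{proof}
Shrink $W$ so that all $P(Y_\sigma)\ge c>0$ on $W$. We integrate over the $kn$ variables $a^s_j$. Distinct tuples $a_i$ use distinct sets of $k$ variables, so Lemma~\ref{cond}(a) gives
\[
\int\prod_i\one_{Y_{f(i)}}(a_i)=\int\prod_iP(Y_{f(i)})(a_i)\ge c^{n^k}\int\prod_i\one_W(a_i)\ge\bigl(c\,\mu(W)\bigr)^{n^k}>0.
\]
The last lower bound is Jensen's inequality, applied once for each $s\in[k]$.
\end{proof}

Fix linear orders on the $M_n$. The set of increasing tuples of $X^j$ belongs to $\B$: for $j=1$ this is trivial, and for $j\ge2$ the set is approximated in measure by finite unions of products of intervals. Its images under permutations partition $X^j$ up to a null set.

\begin{proposition}\label{large}
Suppose $\K$ does not have the $(k,d)$-branching property, and let $0<\eta<1/2$. Every symmetric measurable $A\subseteq X^k$ has a symmetric $\eta$-good subset $A'$ with $P(A')\ge\eta^{d-1}P(A)$.
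\end{proposition}
\begin{proof}
Call $W\in\B$ \emph{settled} if some $\eta$-good $A'\subseteq A\cap W$ satisfies the required inequality on $W$. By locality, a countable union of settled sets is settled, so there is a settled set of largest measure. Suppose that its complement $W$ has positive measure. Then no subset of $W$ of positive measure is settled, and in particular $P(A)>0$ on $W$.

We construct sets $A_\sigma$ for $\sigma\in\{0,1\}^{\le d}$, starting with $A_\emptyset=A$. We shrink $W$ finitely many times, keeping it in $\B$ and of positive measure, so that all sets constructed so far satisfy $P(A_\sigma)\ge\eta^{|\sigma|}P(A)$ on $W$. Suppose $A_\tau$ is constructed and $|\tau|<d$. As $W$ is not settled, $A_\tau\cap W$ is not $\eta$-good. So there is $D_\tau\in\D$ such that, after shrinking $W$, both
\[
A_{\tau1}=A_\tau\cap D_\tau\quad\text{and}\quad A_{\tau0}=A_\tau\setminus D_\tau
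\]
have conditional probability greater than $\eta P(A_\tau)$ on $W$. This completes the construction.

The sets $D_\tau$ generate a finite Boolean algebra. For each $\sigma\in\{0,1\}^d$ in turn, shrink $W$ and choose an atom $Y_\sigma$ of this algebra with $P(Y_\sigma\cap A_\sigma)>0$ on $W$. Put $G_\tau=\{\sigma:Y_\sigma\subseteq D_\tau\}$. If $\sigma$ extends $\tau h$, then $\sigma\in G_\tau$ exactly when $h=1$. By Lemma~\ref{grid} and \L o\'s's theorem, $\K$ encodes this system, a contradiction.

So $X^k$ is settled, by some $A'$. Replace $A'$ by the set of all permutations of its increasing tuples. By locality and the symmetry of $\D$ and $A$, this set has the required properties.
\end{proof}

\section{Equitable decompositions into good sets}

We next turn large good sets into a quasirandom coloring, and then supply the lower colorings. Both steps use random cutting.

\begin{lemma}\label{cut}
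Let $A\subseteq X^j$ be symmetric and measurable, and let $\rho$ be a symmetric $\B$-measurable function with $0\le\rho\le P(A)$. There is a symmetric $A'\subseteq A$ with $P(A')=\rho$. If $j=k$ and $A$ is $\eta$-good, then $A'$ may be taken $\eta$-good.
\end{lemma}
\begin{proof}
We may assume that $A$ is internal. Give the multisets of size $j$ in $M_n$ independent uniform labels in $[0,1]$. For a fixed subset of $M_n^j$ and a fixed $u$, Hoeffding's inequality shows that the measure of its tuples with label at most $u$ is within $|M_n|^{-1/3}$ of its mean, except with probability $\exp(-\Omega(|M_n|^{j-2/3}))$. There are at most $2^{j|M_n|^{j-1}}$ cylinder intersections, and polynomially many sets $\varphi(M_n^k;b)$. Take a union bound over these and over the multiples $u$ of $1/|M_n|$, and pass to the limit. We obtain a symmetric measurable $\xi\colon X^j\to[0,1]$ such that
\[
P(A\cap D\cap\{\xi\le u\})=u\,P(A\cap D)
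\]
for all $u\in[0,1]$, both for $D=X^j$ and, if $j=k$, for all $D\in\D$. Approximation by step functions extends this identity to $\B$-measurable functions $u$. Take $u=\rho/P(A)$, with $0/0=0$, and $A'=A\cap\{\xi\le u\}$.
\end{proof}

Call a symmetric measurable map $\chi_j\colon X^j\to[\ell_j]$ \emph{perfect} if $P(\chi_j^{-1}(c))=1/\ell_j$ for all $c$. A \emph{perfect $k$-decomposition} consists of perfect maps $\chi_1,\dots,\chi_k$. Lemma~\ref{count} holds for it with $\delta=0$.

\begin{proposition}\label{top}
Under the hypotheses of Proposition~\ref{large}, there is a perfect $\chi_k\colon X^k\to[\ell]$ with $\ell=\lceil\eta^{-d}\rceil$ whose color classes are $2\eta$-good.
\end{proposition}
\begin{proof}
We remove $\ell$ disjoint symmetric $\eta$-good sets in turn, each of conditional probability $(1-\eta)/\ell$. At every stage the remainder has conditional probability at least $\eta$. By Proposition~\ref{large} it has a symmetric $\eta$-good subset of conditional probability at least $\eta^d\ge1/\ell$, which Lemma~\ref{cut} cuts down to the right size. Finally, cut the last remainder into $\ell$ symmetric pieces of conditional probability $\eta/\ell$, and add one to each set. In each resulting class, the minority side of any $D\in\D$ has conditional probability at most $2\eta/\ell$.
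\end{proof}

Part (b) of the next lemma is a form of the correspondence of Elek and Szegedy \cite{ES}. Part (a), which allows an exceptional set, will be used again in Section~\ref{strongsec}.

\begin{lemma}\label{approx}
Let $j\ge1$ and $0<\eps<1$. In both statements below, all the $\ell_i$ may be taken larger than any given number.
\begin{itemize}
\item[(a)] Let $A_0,\dots,A_b$ be a measurable partition of $X^j$ with $\mu(A_0)\le\eps^2/(4\,j!)$. There are a perfect $j$-decomposition and a union $\Sigma$ of lower cells of $X^j$ with $\mu(\Sigma)\le\eps$ such that each cell of $X^j$ outside $\Sigma$ has a proportion at least $1-\eps$ of its measure in a single $A_i$ with $i\ge1$.
\item[(b)] Any finitely many bounded $\B_{<j+1}$-measurable functions on powers $X^r$ with $r\ge j$ can be approximated arbitrarily well in $L^1$ by functions constant on the cells of one perfect $j$-decomposition.
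\end{itemize}
\end{lemma}
\begin{proof}
The functions in (b) are approximated by functions of finitely many conditions $x_S\in A$ with $|S|=j$. So (b) follows from (a), applied with $A_0=\emptyset$ to the partition generated by these sets $A$. We prove (a) using (b) for $j-1$, which is trivial when $j=1$.

Classify each $x\in X^j$ by the list of parts containing the $j!$ permutations of its increasing rearrangement. Merge the classes whose list includes $A_0$. This gives a symmetric partition $A'_0,\dots,A'_N$ with $\mu(A'_0)\le\eps^2/4$. Choose $\ell\ge4N/\eps^2$, as large as desired, and put $\beta=\min(1,P(A'_0)+N/\ell)$. Then $\int\beta\le\eps^2/2$.

We remove $\ell$ disjoint symmetric sets in turn, each of conditional probability $(1-\beta)/\ell$. Wherever $\beta<1$, what remains of $A'_1\cup\dots\cup A'_N$ always has conditional probability at least $N/\ell$. So at each step there is a symmetric $\B$-measurable choice of an index $a(x)\in[N]$ for which what remains of $A'_{a(x)}$ has conditional probability at least $1/\ell$ at $x$. We cut the next set from there by Lemma~\ref{cut}. At the end, we share the remainder equally among the $\ell$ sets. This defines a perfect $\chi_j$.

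Outside $A'_0$, the class of $x$ and the order of its coordinates determine the part containing $x$. Hence there are $\B$-measurable maps $i_c\colon X^j\to[b]$ such that
\[
P\bigl(\{x:\chi_j(x)=c,\ x\notin A_{i_c(x)}\}\bigr)\le\beta/\ell .
\]
By (b) for $j-1$, choose $\chi_1,\dots,\chi_{j-1}$ so that, outside some $R\in\B$ with $\mu(R)\le\eps^2/2$, each $i_c$ agrees with a map $i'_c\colon X^j\to[b]$ that is constant on lower cells. In the cell of color $c$ within a lower cell $Z$, the proportion lying outside $A_{i'_c}$ is at most the average of $\beta+\one_R$ over $Z$. Let $\Sigma$ be the union of the $Z$ on which this average exceeds $\eps$. Markov's inequality gives $\mu(\Sigma)\le\eps$.
\end{proof}

\begin{lemma}\label{transfer}
Every perfect $k$-decomposition of $X$ agrees almost everywhere with an ultraproduct of $k$-decompositions of the $M_n$ that are $o(1)$-quasirandom along $\U$. The measures of their cells, and the densities of the relations in them, converge along $\U$ to those in $X$.
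\end{lemma}
\begin{proof}
Take internal versions of the $\chi_j$. Make them symmetric by evaluating them on nondecreasing rearrangements, and make the vertex partition equitable by recoloring $o(|M_n|)$ vertices. For each $j$ and $c$, the ultraproduct of the worst cylinder intersections belongs to $\B$. Perfection therefore gives quasirandomness. Convergence follows from the definition of Loeb measure, since all cells of $X^r$ have positive measure.
\end{proof}

\begin{theorem}[Higher-order stable regularity]\label{main}
Suppose $\K$ does not have the $(k,d)$-branching property, where $d\ge1$. For all $0<\eps<1$ and $\delta\colon\mathbb N\to(0,1]$ there is $L$ such that every $M\in\K$ with $|M|\ge L$ has an $(\eps,\delta,L)$-decomposition in which
\begin{itemize}
\item $\ell_k=\lceil(2^{q+3}/\eps)^d\rceil$, and
\item for each $E\in\Lang$, of arity $r$ say, the lower cells of $M^r$ that contain a cell which is not $\eps$-homogeneous for $E$ have total measure at most $\eps$.
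\end{itemize}
In particular, this holds for every $\NFOP_k$ class, with $d$ depending only on the class.
\end{theorem}
\begin{proof}
Otherwise let $M_n$ be a counterexample for $L=n$, and let $X$ be a limit of these structures. Apply Proposition~\ref{top} with $\eta=\eps/2^{q+3}$ to obtain $\chi_k$. For each $E$ and each assignment $c$ of colors to the $k$-element subsets of $[r]$, let $e_{E,c}$ be the function from Proposition~\ref{excellent}. It satisfies $e_{E,c}(1-e_{E,c})\le\eps/4$, so it is everywhere within $\eps/2$ of $\{0,1\}$.

By Lemma~\ref{approx}(b), choose perfect $\chi_1,\dots,\chi_{k-1}$, each with at least $1/\eps$ colors, such that
\[
\sum_c\|e_{E,c}-\bar e_{E,c}\|_1\le\eps^2/16\qquad\text{for all }E,
\]
where the bar denotes averaging over lower cells. The value of $\bar e_{E,c}$ on a lower cell $Z$ is the density of $E$ in the cell with colors $c$ inside $Z$. Outside a union of lower cells of measure at most $\eps/4$, the average of $\sum_c|e_{E,c}-\bar e_{E,c}|$ over $Z$ is at most $\eps/4$. For such $Z$, every cell inside $Z$ has density within $3\eps/4$ of $\{0,1\}$.

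By Lemma~\ref{transfer}, $\U$-most $M_n$ have a decomposition as in the statement with $L=n$. This is a contradiction. The last sentence of the theorem is Lemma~\ref{hodges}.
\end{proof}

When $k=1$ the only lower cell is $M^r$, so there are no exceptional cells at all.

\section{Lower-order error}

In arity $k+1$ the hypothesis of Theorem~\ref{main} is necessary, even if we ask only for regular cells and allow any bounded number of colors.

\begin{theorem}[Characterization of lower-order error]\label{char}
Suppose all relations have arity $k+1$ and $\K$ is hereditary. Then $\K$ admits lower-order error if and only if it is $\NFOP_k$.
\end{theorem}
\begin{proof}
One direction follows from Theorem~\ref{main}. For the other, suppose that $E(x_1,\dots,x_k;y)$ has $\FOP_k$, after permuting its variables. Put $\kappa=(k+1)^{-k}$ and $\gamma=\kappa/32$. Take $\eps<\gamma^2/4$, and take $\delta$ decreasing fast enough for the uses of Lemma~\ref{count} below. Fix $L$, and let $n\to\infty$.

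Choose a surjection $f\colon[n]^k\to[n]$, no two of whose parallel slices are equal, such that
\begin{equation}\label{equi}
|Q\cap f^{-1}(J)|=|Q|\,|J|/n+o(n^k)
\end{equation}
uniformly over cylinder intersections $Q$ and intervals $J$. For $k=1$ the identity works. For $k\ge2$ a random $f$ works, by the union bound used in Lemma~\ref{cut}. Realize $f$ by elements $a^s_j$ and $b_j$ of some $M\in\K$. Each of these $k+1$ sequences has distinct terms, and by heredity we may assume that $|M|\le(k+1)n$. Regard $f$ as a function on the box $\Pi=\{a_i:i\in[n]^k\}\subseteq M^k$, which has measure at least $\kappa$.

Consider any $(\eps,\delta,L)$-decomposition of $M$. Call $u\in[n]$ \emph{central} for a cell $A\subseteq M^k$ if at least $\gamma|A|$ points of $A\cap\Pi$ have $f\ge u$, and at least $\gamma|A|$ have $f<u$. Call $u$ \emph{central} for a vertex part $V$ if at least $\gamma|V|$ elements $b_j\in V$ have $j\le u$, and at least $\gamma|V|$ have $j\ge u$. Suppose some $u$ is central for both $A$ and $V$. Then $A\times V$ contains two sets of the form $A'\times V'$, each of relative size at least $\gamma^2$, one inside $E$ and the other missing $E$. By Lemma~\ref{count}, each covers a proportion at least $\gamma^2/2$ of every cell inside $A\times V$. So none of these cells is $\eps$-regular.

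Call a lower cell $Z\subseteq M^k$ \emph{rich} if $|Z\cap\Pi|\ge\kappa|Z|/2$. The rich lower cells have total measure at least $\kappa/2$. Fix one, and let $I_Z$ be the set of values that are central for some cell $A\subseteq Z$. This is a union of at most $L$ intervals. In each such $A$, at most $2\gamma|A|+o(n^k)$ points $x\in A\cap\Pi$ have a value $f(x)$ that is not central for $A$. Now $Z$ is a cylinder intersection of size $\Omega_L(n^k)$, so summing over $A$ and using \eqref{equi} gives
\[
|[n]\setminus I_Z|\le(4\gamma/\kappa+o(1))\,n=(1/8+o(1))\,n .
\]
Similarly, at most $2\gamma|M|\le n/16$ values $j$ are not central for the vertex part containing $b_j$. Hence the vertex parts $V$ that have a central value in $I_Z$ contain at least $n/2$ vertices in total.

For each such $V$, choose a cell $A\subseteq Z$ sharing a central value with $V$. The lower cell of any tuple in $Z\times V$ contains a cell inside $A\times V$. So the lower cells that contain irregular cells have total measure at least $\kappa/(4(k+1))>\eps$.
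\end{proof}

\section{Strong stability}\label{strongsec}

For the rest of the paper $k\ge2$, the language has a single relation $E$ of arity $r=k+1$, and $\alpha=k/r$. Note that $2\alpha>1$.

Given a partition $A_0,\dots,A_b$ of the $k$-tuples, a \emph{polyad} is a set of $r$-tuples obtained by requiring the $i$th face to lie in $A_{c_i}$ for each $i$, where $c_1,\dots,c_r\ge1$. The next definition is the regularity property studied in \cite{CT3}, written for a single vertex set.

\begin{definition}
The class $\K$ is \defn{strongly $k$-stable} if for all $\eps>0$ and $F\colon\mathbb N\to(0,1]$ there is $N$ such that for every $M\in\K$ there is a partition $A_0,\dots,A_b$ of $M^k$, with $b\le N$ and $\mu(A_0)\le\eps$, all of whose polyads are $F(b)$-homogeneous for $E$.

A measurable subset of $X^r$ is \defn{discrete} if for every $\eps>0$ there is a finite measurable partition of $X^k$ with $\mu(A_0)\le\eps$, all of whose polyads are $0$-homogeneous for that subset.
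\end{definition}

Taking common refinements shows that the discrete sets form a Boolean algebra. It contains every measurable set that depends on at most $k$ coordinates. For $k=2$, the last assertion of the next lemma is \cite[Proposition 3.3]{CT3}.

\begin{lemma}\label{discrete}
The class $\K$ is strongly $k$-stable if and only if $E$ is discrete in every limit of $\K$. In that case $\K$ admits face error.
\end{lemma}
\begin{proof}
Suppose $\K$ is strongly $k$-stable, and fix $\eps$ and a limit $X$. Let $z_n(b)$ be the least $z$ for which some partition $A_0,\dots,A_b$ of $M_n^k$ with $\mu(A_0)\le\eps$ has all polyads $z$-homogeneous. If $z(b)=\lim_\U z_n(b)$ were positive for all $b$, the definition would fail for $F=z/2$. So some $z(b)$ is zero, and the ultraproduct of the corresponding partitions is as required.

Conversely, suppose $M_N$ is a counterexample to the definition for $\eps$, $F$, and $N$. Partitions into singletons show that $|M_N|\to\infty$. If $E$ is discrete in the limit, take an internal partition witnessing this for $\eps/2$. Each null polyad has $o(|M_N|^r)$ tuples along $\U$. The hypergraph removal lemma \cite{Go,NRS,RS} says that such a polyad can be emptied by deleting $o(|M_N|^k)$ tuples from the parts defining it. Move these tuples to $A_0$. The other polyads have measure bounded below and are $o(1)$-homogeneous, a contradiction.

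For the last assertion, take a limit of counterexamples to Definition~\ref{errors}(b). Apply Lemma~\ref{approx}(a), with $j=k$ and parameter $\eps/(2r)$, to a partition witnessing discreteness. By Lemma~\ref{count}, each face of a random point of a cell $C\subseteq X^r$ is uniformly distributed on a cell of $X^k$. So if no face of $C$ lies in $\Sigma$, all but a proportion $\eps/2$ of $C$ lies in one polyad, and $C$ is $\eps/2$-homogeneous. Lemma~\ref{transfer} gives a contradiction.
\end{proof}

\begin{definition}
Let $\pi=(p_1,\dots,p_n)$ be a nondecreasing sequence of primes, and put $G_\pi=\F_{p_1}\times\dots\times\F_{p_n}$. For $g\in G_\pi$, let $v(g)\le n$ be the number of leading zero digits of $g$. A \defn{$\pi$-graph} is an $r$-partite $r$-uniform hypergraph whose vertices have labels in $G_\pi$, not necessarily distinct, such that a transversal is an edge exactly when $v$ of the sum of its labels is even. Let $H_\pi$ be the $\pi$-graph in which each vertex class is a copy of $G_\pi$.

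A \defn{tree} is a nonempty set $\T$ of such sequences closed under initial segments. Let $\K_\T$ be the hereditary class of all finite $\pi$-graphs with $\pi\in\T$.
\end{definition}

We will show that $\K_\T$ is strongly $k$-stable exactly when $\T$ has no infinite branch. The analytic input is a strict form of Young's inequality, in the spirit of Fournier \cite{Fo}.

\begin{lemma}\label{young}
For every $a>0$ there is $\theta(a)<1$ with the following property. Let $p>(r+1)^{rs}$ be prime, and let $\mu_1,\dots,\mu_r$ be measures on $\F_p$ of mass at most $1$, each supported on at most $s$ points. Put $w(x)=\prod_i\mu_i(x_i)$ on $\Omega=\{x:\sum_ix_i=0\}$. If $w\le1-a$ on $\Omega$, then $\sum_\Omega w^\alpha\le\theta(a)$.
\end{lemma}
\begin{proof}
By Dirichlet's approximation theorem, multiplication by some nonzero element of $\F_p$ moves all the supports into $(-p/r,p/r)$. So it suffices to prove the statement for finitely supported measures on $\mathbb Z$. Suppose that $\sum_\Omega w^\alpha\to1$ along a sequence of such measures.

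Put $w_i(x)=\prod_{j\ne i}\mu_j(x_j)$. Each $w_i$ has mass at most $1$ on $\Omega$, and $w^\alpha$ is the geometric mean of the $w_i$. Their arithmetic mean exceeds it by at least $(\sqrt{w_i}-\sqrt{w_j})^2/r$. It follows that the mass of each $\mu_i$ tends to $1$ and, by Cauchy--Schwarz, that $\|w_i-w_j\|_1\to0$.

Let $u_i(t)=|\widehat{\mu_i}(t)|$ for $t\in\mathbb R/\mathbb Z$. Integrating a character of $x_i$ against $w_i$ and against another $w_j$ gives
\[
u_i=\prod_{j\ne i}u_j+o(1),
\]
uniformly in $t$. Since $r\ge3$, the function $u=\max_iu_i$ satisfies $u\le u^2+o(1)$, so its values are within $o(1)$ of $\{0,1\}$. It is continuous and $u(0)\to1$, so $u\to1$ uniformly. By the displayed identity, every $u_i$ tends to $1$ uniformly. By Parseval's identity, each $\mu_i$ has an atom $z_i$ of mass $1-o(1)$. Thus $w_i$ is concentrated on the point of $\Omega$ that agrees with $z$ outside the $i$th coordinate. As $\|w_1-w_2\|_1\to0$, we get $z\in\Omega$. But $w(z)\to1$, a contradiction.
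\end{proof}

Fix $G=G_\pi$ and probability measures $\mu_1,\dots,\mu_r$ on $G$. A \emph{ball} of depth $m$ is a coset of $G_m=\{g:v(g)\ge m\}$. A \emph{node} of depth $m$ is a product $B=B_1\times\dots\times B_r$ of balls of depth $m$ whose sum is $G_m$. The nodes form a rooted tree under inclusion. The \emph{weight} of $B$ is $w(B)=\prod_i\mu_i(B_i)$, and its $i$th face has weight $w_i(B)=\prod_{j\ne i}\mu_j(B_j)$. Any $r-1$ of the balls determine the last, so incomparable nodes have disjoint $i$th faces. Hence H\"older's inequality gives, for every antichain $\A$,
\begin{equation}\label{holder}
\Psi(\A):=\sum_{B\in\A}w(B)^\alpha\le\prod_{i=1}^r\Bigl(\sum_{B\in\A}w_i(B)\Bigr)^{1/r}\le1 .
\end{equation}
For $0\le\beta\le\gamma\le1$, let $\A(\gamma,\beta)$ be the antichain of nodes that have weight in $[\beta,\gamma)$ and whose parent has weight at least $\gamma$.

\begin{lemma}\label{scales}
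There is a constant $C=C(r)$ with the following property. Let $\gamma_0,\dots,\gamma_m\in(0,1]$ satisfy $\gamma_{s+1}\le\gamma_s/2$. If all primes in $\pi$ are sufficiently large in terms of $r$ and $\gamma_m$, then
\[
\sum_{s<m}\Psi\bigl(\A(\gamma_s,\gamma_{s+1})\bigr)\le C .
\]
\end{lemma}
\begin{proof}
Consider a path from a node $B$ of positive weight down to a node $B'$ with $w(B')=(1-u)w(B)$. Its \emph{side nodes} are the nodes off the path whose parent is on the path and is not $B'$. We claim that
\begin{equation}\label{side}
\Psi(\text{side nodes})\le r^2u^{2\alpha}\,w(B)^\alpha .
\end{equation}
Condition the measures on $B$, so that $w(B)=1$. A side node differs from its sibling on the path in at least two coordinates $i,j$. In these coordinates its balls lie in $B_i\setminus B'_i$ and $B_j\setminus B'_j$, each of which has measure at most $u$. For the side nodes with given $i,j$, two of the sums in \eqref{holder} are therefore at most $u$, and the others are at most $u^2$. This proves \eqref{side}.

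Put $\psi(u)=(1-u)^\alpha+r^2u^{2\alpha}$. As $2\alpha>1$, we can choose $a\in(0,1/2)$ with $\psi<1$ on $(0,a]$. Then choose $a'\in(0,a/2)$ and $\theta<1$ such that
\[
\theta(a/2)+r^2(a')^{2\alpha}\le\theta\qquad\text{and}\qquad\psi\le\theta\ \text{ on }[a',a].
\]
Call a node \emph{heavy} if its weight is at least $\gamma_m$. The \emph{spine} of a heavy node $B$ consists of $B$ and its descendants of weight greater than $(1-a')w(B)$. It is a path, since incomparable nodes are disjoint. The \emph{successors} of $B$ are the heavy nodes off the spine whose parent is on the spine. We show that
\begin{equation}\label{contract}
\Psi(\text{successors of }B)\le\theta\,w(B)^\alpha .
\end{equation}

Let $B^*$ be the last node of the spine. Suppose first that $B^*$ has a child $B'$ of weight $(1-u)w(B)$ with $u\le a$. Then $u\ge a'$, and each successor is $B'$ or a side node of the path from $B$ to $B'$. So \eqref{side} bounds the left side of \eqref{contract} by $\psi(u)w(B)^\alpha$. Otherwise every child of $B^*$ has weight at most $(1-a/2)w(B^*)$. The children correspond to $r$-tuples of next digits with sum zero, and the heavy children use at most $1/\gamma_m$ digits in each coordinate. Apply Lemma~\ref{young} to the conditional distributions of the next digits, restricted to these values. The heavy children contribute at most $\theta(a/2)w(B)^\alpha$. The other successors are side nodes of the spine and contribute at most $r^2(a')^{2\alpha}w(B)^\alpha$. This proves \eqref{contract}.

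Start at the root and take successors repeatedly. By \eqref{contract}, the nodes $B$ so obtained satisfy $\sum w(B)^\alpha\le1/(1-\theta)$, and their spines cover all heavy nodes. Weights along a spine vary by a factor less than $2$. So a spine meets at most two of the antichains $\A(\gamma_s,\gamma_{s+1})$, each in one node. We may take $C=2/(1-\theta)$.
\end{proof}

\begin{proposition}\label{tame}
If $\T$ has no infinite branch, then $\K_\T$ is strongly $k$-stable.
\end{proposition}
\begin{proof}
Let $X$ be a limit of $\pi_n$-graphs with $\pi_n\in\T$. The sequences that are initial segments of $\U$-most $\pi_n$ form a chain in $\T$, so there is a longest one, $\rho$. Let $\pi'_n$ be what remains of $\pi_n$ after $\rho$. By maximality and monotonicity, for any given bound, all primes in $\pi'_n$ exceed that bound for $\U$-most $n$.

Partition $X$ according to the vertex class and the first $|\rho|$ digits of the label. It suffices to show that $E\cap Y$ is discrete for each product $Y=Y_1\times\dots\times Y_r$ of parts of positive measure. The relation $E$ is constant on $Y$ unless the $Y_i$ lie in distinct classes and their initial digits sum to zero. In that case $E$ is determined on $Y$ by the parity of $v(\sum_ig_i)$, where $g_i\in G_{\pi'_n}$ is the rest of the label of $x_i$. Let $\mu_i$ be the distribution of $g_i$ in the $n$th structure.

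Fix $\eta>0$. There is $\gamma>0$ such that $\lim_\U\Psi(\A(\gamma,\beta))\le\eta$ for all $\beta\in(0,\gamma)$. Indeed, otherwise we could choose more than $C/\eta$ successive scales contradicting Lemma~\ref{scales}. Choose $\beta_n$ tending to $0$ along $\U$ so slowly that $\Psi(\A(\gamma,\beta_n))\le2\eta$.

Every node $B$ has a face of weight at most $w(B)^\alpha$. So there is a set of $k$-tuples of measure at most $2\eta$ that contains a face of every tuple whose labels lie in a node of $\A(\gamma,\beta_n)$. The other nodes of $\A(\gamma,0)$ have weight less than $\beta_n$. By \eqref{holder} their total weight is at most $\beta_n^{1/r}$, which is zero in the limit.

For each remaining tuple, all nodes containing $g=(g_1,\dots,g_r)$ have weight at least $\gamma$. There are at most $1/\gamma$ inclusion-minimal nodes $B$ of weight at least $\gamma$. For each of them, let $h_{B,i}(g_i)$ be the number of leading digits in which $g_i$ agrees with $B_i$, counted up to the depth of $B$. The deepest node containing $g$ has depth
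\[
v\Bigl(\sum_ig_i\Bigr)=\max_B\min_i h_{B,i}(g_i).
\]
The parity of this number is determined by the parities of the $h_{B,i}(g_i)$ and the comparisons between them. These are boundedly many conditions, each involving at most $2\le k$ coordinates. So $E\cap Y$ agrees with a discrete set at almost every tuple with no face in a certain set of measure at most $2\eta$. As $\eta$ was arbitrary, $E\cap Y$ is discrete.
\end{proof}

\begin{proposition}\label{branch}
If $\T$ has an infinite branch, then $\K_\T$ is not strongly $k$-stable.
\end{proposition}
\begin{proof}
Let $X$ be a limit of the $H_\pi$ along the branch, with vertex classes $Y_1,\dots,Y_r$. Let $\nu_m$ be $\mu$ conditioned on $\{x\in\prod_iY_i:v(\sum_ix_i)=m\}$, a finite disjoint union of boxes. Then $\nu_m(E)$ alternates between $1$ and $0$. Under $\nu_m$ the $i$th face is uniform on $\prod_{j\ne i}Y_j$.

Suppose $E$ is discrete, and apply Lemma~\ref{approx}(a) with a small $\eps$ to a witnessing partition. Let $R\subseteq X^k$ consist of $\Sigma$ and the points that are not in the majority part of their cell, so that $\mu(R)\le2\eps$. Some union $E'$ of cells of $X^r$ agrees with $E$ at almost every tuple with no face in $R$. Hence $|\nu_m(E)-\nu_m(E')|\le2r^{k+1}\eps<1/3$ for all $m$. We obtain a contradiction by showing that $\nu_m(E')$ converges.

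By Lemma~\ref{count}, the $\nu_m$-measure of a cell is a fixed multiple of that of the block $V_1\times\dots\times V_r$ containing it. Let $f_{i,m}$ be the conditional expectation of $\one_{V_i}$ on $Y_i$ given the first $m$ digits. The block has measure $\int\prod_if_{i,m+1}\,d\nu_m$. For $m\ge m_0$ this is within $\sum_i\|f_{i,m+1}-f_{i,m_0}\|_1$ of $\int\prod_if_{i,m_0}\,d\nu_m$, where the norms use the uniform measures on the $Y_i$. The last integral does not depend on $m\ge m_0$. Convergence now follows from the martingale convergence theorem.
\end{proof}

Regard a class of finite hypergraphs as a point of the Cantor space of sets of isomorphism types.

\begin{theorem}[Strong stability is not Borel]\label{nonborel}
For every $k\ge2$, the set of strongly $k$-stable hereditary classes of $(k+1)$-uniform hypergraphs is not Borel.
\end{theorem}
\begin{proof}
The map $\T\mapsto\K_\T$ is Borel, since for each finite $H$ the condition $H\in\K_\T$ is open. By Propositions~\ref{tame} and~\ref{branch}, the preimage of the set in question is the set of trees without an infinite branch. The tree of all finite nondecreasing sequences of primes is isomorphic to $\mathbb N^{<\mathbb N}$, and the set of well-founded subtrees of the latter is not Borel \cite[\S27.A]{Ke}.
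\end{proof}

\section{Face error}

Face error asks for less than strong stability, so Proposition~\ref{branch} does not rule it out. We show that it fails along a constant branch. Terry and Wolf \cite{TW} proved the corresponding fact for the original Green--Sanders hypergraphs when $k=2$.

\begin{lemma}\label{boxes}
For every prime $p$ there is $c=c(p,r)>0$ with the following property. Let $\mathcal P_1,\dots,\mathcal P_r$ be partitions of $G=\F_p^n$ into parts of size at least $2p^3$, and let $\Sigma_1,\dots,\Sigma_r\subseteq G^k$ have density at most $c$. Then there is a box $V=V_1\times\dots\times V_r$ with $V_i\in\mathcal P_i$ such that
\begin{itemize}
\item for each $i$, the $i$th face of $V$ is not contained in $\Sigma_i$, and
\item $V$ contains two boxes of size at least $c|V|$, with $v(\sum_ix_i)$ even throughout one and odd throughout the other.
\end{itemize}
\end{lemma}
\begin{proof}
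Put $\gamma=1/(8r)$. For a part $W$, let $B(W)$ be the deepest ball containing at least $(1-\gamma)|W|$ of its points, and let $s(W)\le n-3$ be its depth. Let $m$ be least such that, for some $i$, the parts $W\in\mathcal P_i$ with $s(W)\le m$ cover at least $\gamma|G|$ points. We may assume $i=1$. Let $U$ be the union of these parts, and let $U_s\subseteq U$ be the union of those with $s(W)=s$.

Choose $x_1\in U$ uniformly, let $V_1$ be its part, and put $s=s(V_1)$. Then choose $x'_1\in V_1$ and $\sigma\in G_s$ uniformly and independently. Finally choose $(x_2,\dots,x_r)$ uniformly subject to $\sum_ix_i=\sigma$, and let $V_i$ be the part of $x_i$. Consider the following events.
\begin{itemize}
\item[$D_1$:] We have $x_1\in B(V_1)$ and $v(x'_1-x_1)\le s$. Moreover $v(\sigma)$ is the member of $\{s+1,s+2\}$ whose parity is opposite to that of $v(x'_1-x_1)$.
\item[$D_2$:] For all $i\ge2$, we have $s(V_i)\ge m$ and $x_i\in B(V_i)$.
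\end{itemize}
By the maximality of $s$, we have $\Pr(D_1)\ge(1-\gamma)\gamma p^{-3}$. Since $r\ge3$, each $x_i$ with $i\ge2$ is uniform on $G$ given $(x_1,x'_1,\sigma)$. The minimality of $m$ therefore gives $\Pr(D_2\mid D_1)\ge1-2r\gamma=3/4$. So $\Pr(D_1\cap D_2)\ge c_0:=\gamma/(2p^3)$.

For $i\ge2$, the $i$th face of $x$ is uniform on $U\times G^{r-2}$, so it lies in $\Sigma_i$ with probability at most $c/\gamma$. The first face has density $h(-x_2-\dots-x_r)/\mu(U)$. Here $h=\sum_s\Ex_s\one_{U_s}$, where $\Ex_s$ averages over balls of depth $s$. As the $U_s$ are disjoint,
\[
\|h\|_2^2\le2\sum_{s\le s'}\langle\Ex_s\one_{U_s},\one_{U_{s'}}\rangle\le2\sum_s\mu(U_s)\le2 .
\]
So the first face lies in $\Sigma_1$ with probability at most $\sqrt{2c}/\gamma$. For small $c$ these probabilities sum to at most $c_0/2$. We can then fix a box $V$ that satisfies the first conclusion and has $\Pr(D_1\cap D_2\mid V)\ge c_0/2$.

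Let $B_i$ be the ball of depth $s$ containing $B(V_i)$. These balls sum to $G_s$, and their product covers at least half of $V$. Given $V$, the tuple $x$ is uniform on $\{x\in V:\sum_ix_i\in G_s\}$, and $x'_1$ is independent and uniform on $V_1$. Hence a proportion at least $c_0/4$ of all pairs $(x,x'_1)\in V\times V_1$ satisfy $D_1\cap D_2$.

Cut each $V_i\cap B_i$ along the balls of depth $s+3$. Cut each $V_i\setminus B_i$ in two according to the parity of $v(y-z_i)$, where $z_i\in B_i$ is fixed. This divides $V$ into at most $(p^3+2)^r$ boxes. Suppose $D_1\cap D_2$ holds, and put $x'=(x'_1,x_2,\dots,x_r)$. The values of $v$ on the coordinate sums of $x$ and $x'$ are $v(\sigma)$ and $v(x'_1-x_1)$, which have opposite parities. Each of these parities is constant on the box containing the tuple. Indeed, if all coordinates lie in their balls $B_i$, the value is at most $s+2$ and is determined by the first $s+3$ digits. If instead $x'_1\notin B_1$, the value at any point $y$ of the box of $x'$ is $v(y_1-z_1)$.

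Under the uniform measure on $V\times V_1$, both $x$ and $x'$ are uniform on $V$. So the entirely even boxes cover a proportion at least $c_0/8$ of $V$, and so do the entirely odd boxes. It suffices to take $c\le c_0/(8(p^3+2)^r)$.
\end{proof}

Let $\T_p$ be the tree of all constant sequences $(p,\dots,p)$.

\begin{proposition}\label{wild}
For every prime $p$, the class $\K_{\T_p}$ does not admit face error. For $k=2$, it does not admit binary $\mathrm{disc}_{2,3}$-error in the sense of \cite{TW} either.
\end{proposition}
\begin{proof}
Take $c$ from Lemma~\ref{boxes}. Choose $c'$ small in terms of $c$ and $r$, then $\eps$ small in terms of $c'$, and take $\delta$ decreasing fast enough for Lemma~\ref{count}. Fix $L$. Let $M=H_\pi$ for a long $\pi\in\T_p$, with vertex classes $Y_1,\dots,Y_r$. Suppose that an $(\eps,\delta,L)$-decomposition of $M$ and a set $\Sigma$ satisfy Definition~\ref{errors}(b).

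Partition $Y_i$ into its intersections with the vertex parts $W$. Merge all intersections of size less than $c'|W|$, together with one other, into a single \emph{special} part. This gives a partition $\mathcal P_i$ whose parts have size at least $2p^3$. Let $\Sigma_i$ be the union of the products of parts of the $\mathcal P_j$, $j\ne i$, that
\begin{itemize}
\item use a special part, or
\item use two parts coming from the same $W$, or
\item lie in a block of $M^k$ of which $\Sigma$ covers a proportion at least $1/(2r)$.
\end{itemize}
The density of $\Sigma_i$ is $O_r(c'+\eps)\le c$.

The box from Lemma~\ref{boxes} lies in a block with distinct vertex parts and fills a proportion at least $(c')^r$ of it. At least half the tuples of this block have no face in $\Sigma$, so the block contains an $\eps$-regular cell $C$. But it also contains a box inside $E$ and a box missing $E$, each of relative size at least $c(c')^r$. By Lemma~\ref{count}, each covers a proportion at least $c(c')^r/2$ of $C$. This is impossible when $\eps<c(c')^r/4$.

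In the setting of \cite{TW}, the set $\Sigma$ is again a small set of pairs from a large equipartition, and we find the block in the same way. All triads in that block are $\mathrm{disc}_{2,3}$-regular, which by definition includes the quasirandomness of their three graphs. Take the triad formed by the densest graph on each of the three pairs. These graphs have density at least $1/\ell_2$, so the triangle counting lemma replaces Lemma~\ref{count} and gives the same contradiction.
\end{proof}

Stability, bounded $\mathrm{VC}_k$-dimension, and $\NFOP_k$ all have the form ``for some $m$, no member of the class lies in $\mathcal O_m$'', where $\mathcal O_m$ is the family of finite structures containing a witness of size $m$. By Theorem~\ref{char}, so does admitting lower-order error. Our last result is that admitting face error does not.

\begin{theorem}[No order property characterizes face error]\label{noop}
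Let $k\ge2$. There is no sequence $\mathcal O_1,\mathcal O_2,\dots$ of families of finite $(k+1)$-uniform hypergraphs such that a hereditary class of $(k+1)$-uniform hypergraphs admits face error if and only if it is disjoint from some $\mathcal O_m$. For $k=2$, the same holds for binary $\mathrm{disc}_{2,3}$-error in the sense of \cite{TW}.
\end{theorem}
\begin{proof}
Suppose there were such a sequence, and let $p_m$ be the $m$th prime. By Proposition~\ref{wild}, the class $\K_{\T_{p_m}}$ meets $\mathcal O_m$, say in a $\pi_m$-graph with $\pi_m\in\T_{p_m}$. Let $\T$ consist of the initial segments of all the $\pi_m$. Each first entry has only finitely many extensions in $\T$, so $\T$ has no infinite branch. By Proposition~\ref{tame} and Lemma~\ref{discrete}, the class $\K_\T$ admits face error, and hence binary error when $k=2$. But $\K_\T$ meets every $\mathcal O_m$.
\end{proof}

\end{document}
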